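\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{fullpage}
\allowdisplaybreaks

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
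\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Corr}{Corr}
\DeclareMathOperator{\onb}{onb}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\KK}{KK}
\DeclareMathOperator{\K}{K}

\begin{document}
\title{Classification of actions of tensor categories on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Kirchberg--Phillips theorem for actions of an arbitrary countable unitary tensor category $\cC$: amenable outer actions on stable Kirchberg algebras are classified up to cocycle conjugacy by $\cC$-equivariant $\KK$-theory, and every equivariant $\KK$-equivalence lifts to a cocycle conjugacy. When $\cC$ is amenable, for instance a fusion category, this covers all outer actions and shows that the Kirchberg models constructed by Kitamura are unique after stabilization. We deduce equivariant $\cO_2$- and $\cO_\infty$-absorption theorems and a classification of irreducible finite index inclusions of Kirchberg algebras with amenable standard invariant.
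\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By Popa's theorem \cite{Popa}, an amenable subfactor of the hyperfinite II$_1$ factor is determined by its standard invariant, which can be viewed as a unitary tensor category together with a Q-system. For C*-algebras, a classification of quantum symmetries must also involve topological data. The natural first class to consider is that of Kirchberg algebras. These are classified by $\KK$-theory \cite{Kirchberg,Phillips}, and Gabe and Szab\'o \cite{GS} extended this classification to amenable actions of groups.

Several steps towards the same result for a countable unitary tensor category $\cC$ have been taken. Arano, Kitamura and Kubota \cite{AKK} introduced the invariant $\KK^\cC$. Kitamura \cite[Theorem 1.1]{Kit} proved that every $\cC$-action on a separable nuclear C*-algebra is $\KK^\cC$-equivalent to an outer action on a Kirchberg algebra. Gir\'on Pacheco, Kitamura and Neagu proved a stable uniqueness theorem for $\KK^\cC$ in \cite{GKN1}. In \cite{GKN2} they introduced a notion of amenability for $\cC$-actions, the amplified quasicentral approximation property, and refined Kitamura's theorem so that it preserves this property. We call such actions \emph{amenable}. Every action of an amenable category, in particular of a fusion category, is amenable.

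These results leave open whether $\KK^\cC$ determines the action. For categories that do not come from groups, the classification theorems we are aware of need a Rokhlin property or an inductive limit decomposition; see for example \cite{GPS} for $3$-cocycle twists of finite groups. (Further work on outer actions on Kirchberg algebras is announced in \cite{GKN2}, but it was not available to us.) Our main result is the classification for every $\cC$.

\begin{thm}[Section \ref{sec:class}]\label{main:1}
Let $\cC$ be a countable unitary tensor category, and let $A$ and $B$ be Kirchberg algebras with amenable outer $\cC$-actions. Every invertible $\mathbf{x}\in\KK^\cC(A,B)$ is the class of a $\cC$-equivariant imprimitivity bimodule. Moreover, $\mathbf{x}$ is the class of a cocycle conjugacy in each of the following cases.
\begin{enumerate}
\item $A$ and $B$ are stable.
\item $A$ and $B$ are unital, and $\mathbf{x}$ sends $[1_A]\in\K_0(A)$ to $[1_B]$.
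\end{enumerate}
\end{thm}

No UCT, Rokhlin or absorption hypothesis is made. Together with the existence theorems above, this turns the construction of \cite{Kit} into a one-to-one correspondence.

\begin{thm}[Corollary \ref{cor:bijection}]\label{main:2}
Every amenable $\cC$-action on a separable nuclear C*-algebra is $\KK^\cC$-equivalent to an amenable outer action on a stable Kirchberg algebra, which is unique up to cocycle conjugacy. In particular, if $\cC$ is amenable, the cocycle conjugacy classes of outer $\cC$-actions on stable Kirchberg algebras are in bijection with the $\KK^\cC$-equivalence classes of separable nuclear $\cC$-C*-algebras.
\end{thm}

Theorem \ref{main:1} comes from a classification of morphisms. We call a Kirchberg algebra \emph{standard} if it is unital and $[1]=0$ in its $\K_0$-group.

\begin{thm}[Section \ref{sec:morphisms}]\label{main:3}
Let $A$ and $B$ be standard Kirchberg algebras with $\cC$-actions. Suppose that the action on $A$ is amenable and that the action on $B$ is outer. Then taking classes gives a bijection from the set of unital $\cC$-$*$-homomorphisms $A\to B$ modulo asymptotic unitary equivalence onto $\KK^\cC(A,B)$.
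\end{thm}

We give two applications. First, amenable outer actions on Kirchberg algebras absorb the trivial action on $\cO_\infty$, and there is exactly one amenable outer action on $\cO_2$ that is $\KK^\cC$-equivalent to $0$. An outer action on a unital Kirchberg algebra becomes this action after tensoring with $\cO_2$ if and only if it is amenable (Corollary \ref{cor:absorb}). Hence, for each $\cC$, the amenability assumption in Theorem \ref{main:1} is either automatic or cannot be omitted. Second, we obtain a counterpart of Popa's theorem for inclusions of Kirchberg algebras (Corollary \ref{cor:inclusion}).

We now describe the proof. Its outline is that of Gabe \cite{Gabe2} and Gabe--Szab\'o \cite{GS}: one proves a domination theorem and an $\cO_2$-embedding theorem, and combines them with stable uniqueness. Two tools of the group case are missing. A $\cC$-action does not induce an action on the central sequence algebra, and $\cC$ need not act on $\bC$, so there is no trivial action to embed into. We replace the first tool by an explicit formula for the coefficients of the regular equivariant correspondence (Lemma \ref{lem:coeff}). It reduces equivariant domination to the construction of a single sequence of isometries. For the embedding theorem, we start from an arbitrary equivariant representation and use domination to find a scaling element, in the sense of Blackadar and Cuntz \cite{BC}, among its asymptotic self-intertwiners. This produces a projection that cuts the representation down to an embedding.

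The paper is organized as follows. Section \ref{sec:strict} translates actions and amenability into formulas for endomorphisms. Sections \ref{sec:dom} and \ref{sec:O2} contain the domination and embedding theorems. We prove Theorem \ref{main:3} in Section \ref{sec:morphisms} and the remaining results in Section \ref{sec:class}.

\section{Strict actions and their coefficients}\label{sec:strict}

We use the standard facts on purely infinite simple C*-algebras in \cite[Chapters 4 and 6]{Rordam}. We write $e_{mn}$ for the matrix units of $\bK$ and put $P_k:=\sum_{n\leq k}e_{nn}$. The Hilbert module $\ell^2(B)$ is identified with the first column of $B\otimes\bK$. Paths are norm-continuous and indexed by $[0,\infty)$ unless stated otherwise. Convergence of maps is pointwise in norm.

\subsection{Conventions on tensor categories and their actions}
We follow \cite[Section 3.1]{Kit} and assume that $\cC$ is strict. A \emph{$\cC$-action} on $A$ is a unitary tensor functor $\alpha\colon\cC\to\Corr(A)$. It is \emph{outer} if it is full. A $\cC$-$(A,B)$-correspondence $E$ carries coherent bimodule isometries $\alpha(\pi)\otimes_AE\to E\otimes_B\beta(\pi)$, which are unitary if $E$ is non-degenerate. When $E=B$ and $A$ acts through a $*$-homomorphism $A\to B$, we speak of a \emph{$\cC$-$*$-homomorphism}. It is a \emph{cocycle conjugacy} if this $*$-homomorphism is bijective. Actions are transported along Morita equivalences, and this preserves outerness and the $\KK^\cC$-equivalence class.

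Let $\cW$ be the monoid of words in $\Irr\cC\setminus\{\one\}$, where the unit object $\one$ is identified with the empty word. The word $w=\pi_1\cdots\pi_n$ stands for the object $\pi_n\otimes\cdots\otimes\pi_1$. We put $(w,w'):=\Hom_\cC(w,w')$ and $T\times T':=T'\otimes T$. For $\pi\in\Irr\cC$, let $\onb(\pi,w)$ be an orthonormal basis of $(\pi,w)$ for the inner product $T^*T'$.

\begin{df}
A \emph{strict action} on a unital C*-algebra $M$ consists of unital $*$-endomorphisms $(\alpha_w)_{w\in\cW}$ and linear maps $(w,w')\ni T\mapsto\alpha(T)\in M$ preserving identities, composition and adjoints, such that $\alpha_\one=\id$, $\alpha_{ww'}=\alpha_w\alpha_{w'}$, and
\[
\alpha(T)\alpha_w(a)=\alpha_{w'}(a)\alpha(T),\qquad \alpha(T\times\id_u)=\alpha(T),\qquad \alpha(\id_u\times T)=\alpha_u(\alpha(T)).
\]
We write $T$ for $\alpha(T)$. An element is \emph{invariant} if it is fixed by all $\alpha_w$. It then commutes with every $T$.
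\end{df}

A strict action on $M$ induces strict actions on corners by invariant projections, on $M\otimes D$ for unital $D$, on $\cM(M\otimes\bK)$, and on sequence algebras, path algebras and ultrapowers. In a tensor product, the action on the second factor is always trivial.

\begin{rem}\label{rem:strict}
Every $\cC$-action on a standard Kirchberg algebra $A$ is given by a strict action. Indeed, for $\pi\in\Irr\cC$ the right module $\alpha(\pi)$ is non-zero, finitely generated and projective. Its class is $[1_A]\otimes[\alpha(\pi)]=0$, so it is isomorphic to $A$. Choose a generator $1_\pi$ with $\langle1_\pi,1_\pi\rangle=1$, and let $1_w\in\alpha(w)$ be the image of $1_{\pi_n}\otimes\cdots\otimes1_{\pi_1}$. The formulas $a1_w=1_w\alpha_w(a)$ and $T1_w=1_{w'}\alpha(T)$ define the strict action. We always use this description.
\end{rem}

For $\sigma\in\Irr\cC$, let $d_\sigma$ be its dimension. Fix a standard solution $R_\sigma\in(\one,\ol\sigma\sigma)$, $\ol R_\sigma\in(\one,\sigma\ol\sigma)$ of the conjugate equations. For a strict action $\beta$ on $M$ we have
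\[
R_\sigma^*R_\sigma=\ol R_\sigma^*\ol R_\sigma=d_\sigma,\qquad \ol R_\sigma^*\beta_\sigma(R_\sigma)=1=R_\sigma^*\beta_{\ol\sigma}(\ol R_\sigma).
\]
The partial trace $\tr_\sigma(m):=R_\sigma^*\beta_{\ol\sigma}(m)R_\sigma$ satisfies
\begin{equation}\label{eq:tr}
\tr_\sigma(\beta_\sigma(b)m\beta_\sigma(c))=b\tr_\sigma(m)c\qquad(b,c,m\in M).
\end{equation}

\subsection{Morphisms and intertwiners}
Let $\alpha$ and $\beta$ be strict actions on $A$ and $M$. A \emph{morphism} $\phi\colon A\to M$ is a $*$-homomorphism together with partial isometries $(v_w)_{w\in\cW}$ such that $v_\one=v_w^*v_w=\phi(1)$, $v_wv_w^*=\beta_w(\phi(1))$, and
\begin{equation}\label{eq:morphism}
v_w\phi(\alpha_w(a))=\beta_w(\phi(a))v_w,\qquad v_{ww'}=\beta_w(v_{w'})v_w,\qquad Tv_w=v_{w'}\phi(T)\quad(T\in(w,w')).
\end{equation}
As in \cite{GN,GKN1}, we identify it with the family of linear contractions $\phi_w(a):=v_w\phi(a)$. Morphisms are composed by $(\psi\phi)_w=\psi_w\phi_w$. For a unitary $U\in M$, the formula $(\Ad U)_w(m):=\beta_w(U)mU^*$ defines a morphism, and $\psi\circ\Ad U=\Ad\psi(U)\circ\psi$ for unital $\psi$. Two morphisms $\phi,\psi$ are \emph{asymptotically unitarily equivalent} if $\Ad U_t\circ\phi\to\psi$ for a path of unitaries $U_t$. A \emph{test set} is a finite subset of $\cW\times A$.

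In the situation of Remark \ref{rem:strict}, morphisms $A\to B$ are exactly the $\cC$-$*$-homomorphisms. Likewise, morphisms $A\to\cM(B\otimes\bK)$ are exactly the $\cC$-equivariant structures on correspondences with underlying module $\ell^2(B)$, called cocycle representations in \cite{GKN1}. Here $\phi_w(a)$ is the operator associated with $1_wa\in\alpha(w)$, and $\ell^2(B)\otimes_B\beta(w)$ is identified with $\ell^2(B)$ by $\eta\otimes1_wb\mapsto\beta_w(\eta)b$.

For $x,y\in M$, we define the \emph{coefficients}
\[
\phi[y,x]_w(a):=\beta_w(y)^*\phi_w(a)x,\qquad\phi[x]:=\phi[x,x].
\]
They are determined by their components at irreducible objects, because
\begin{equation}\label{eq:decomp}
\phi[y,x]_w(a)=\sum_{\pi\in\Irr\cC}\ \sum_{T\in\onb(\pi,w)}T\,\phi[y,x]_\pi(T^*a).
\end{equation}

An \emph{intertwiner} from $\theta$ to $\phi$ is an element $x\in\phi(1)M\theta(1)$ with $\phi_w(a)x=\beta_w(x)\theta_w(a)$ for all $w$ and $a$. Products and adjoints of intertwiners are intertwiners. So the self-intertwiners of $\theta$ form a C*-algebra $\End(\theta)$ with unit $\theta(1)$. We write $\theta\cong\phi$ if some intertwiner satisfies $x^*x=\theta(1)$ and $xx^*=\phi(1)$, and we use the same notation for morphisms into matrix algebras. If $z$ is a partial isometry with $zz^*\in\End(\theta)$, then $\theta[z]$ is a morphism with unit $z^*z$. We call $\theta$ \emph{$\cO_2$-stable} if $\End(\theta)$ contains $\cO_2$ unitally.

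\begin{lem}\label{lem:intertwiner}
Let $\phi,\theta\colon A\to M$ be morphisms.
\begin{enumerate}
\item If $y=y^*\in\End(\theta)$ and $x\in\phi(1)M$ satisfy $\phi[x]=\theta[y]$, then $x$ is an intertwiner from $\theta$ to $\phi$ with $x^*x=y^2$.
\item Let $s_1,s_2\in\End(\theta)$ generate a unital copy of $\cO_2$, and let $x$ be an intertwiner from $\theta$ to $\phi$ with $x^*x=\theta(1)$. Then the row $(\phi(1)-xx^*+xs_1x^*,\ xs_2)$ implements $\phi\oplus\theta\cong\phi$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), evaluation at $(\one,1)$ gives $x^*x=y^2$, so $x=x\theta(1)$. Put $D:=\phi_w(a)x-\beta_w(x)\theta_w(a)$. The four terms of $D^*D$ are equal to $\theta(a^*a)y^2$ with signs $+,-,-,+$. Hence $D=0$. In (2), the two entries are intertwiners. They are partial isometries with sources $\phi(1)$ and $\theta(1)$, and their ranges add up to $\phi(1)$.
\end{proof}

\subsection{Regular coefficients and amenability}
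For a morphism $\phi\colon A\to M$ and $\sigma\in\Irr\cC$, put
\[
L_\sigma x:=\tr_\sigma(v_\sigma x)\qquad(x\in M).
\]
By \eqref{eq:tr}, we have $hL_\sigma x=L_\sigma(hx)$ for $h\in\End(\phi)$. For a finite set $S\subset\Irr\cC$ and a linear map $\kappa=(\kappa_{\tau\sigma})\colon A\to\bM_S(M)$, we define
\begin{equation}\label{eq:hat}
\wh\kappa_w(a):=\sum_{\sigma,\tau\in S}d_\tau^{-1}\sum_{T\in\onb(\tau,\sigma w)}\tr_\sigma\bigl(T\,\kappa_{\tau\sigma}(T^*\alpha_\sigma(a))\bigr).
\end{equation}
For fixed $S$, the assignment $\kappa\mapsto\wh\kappa$ is continuous for pointwise convergence.

\begin{lem}\label{lem:coeff}
Let $\phi\colon A\to M$ be a morphism.
\begin{enumerate}
\item Suppose that $x_\sigma,y_\sigma\in M$ $(\sigma\in S)$ satisfy $\phi[y_\tau,x_\sigma]_\one=\kappa_{\tau\sigma}$ and $\phi[y_\tau,x_\sigma]_\pi=0$ for all $\pi\in\Irr\cC\setminus\{\one\}$. Then $\phi\bigl[\sum_\tau L_\tau y_\tau,\sum_\sigma L_\sigma x_\sigma\bigr]=\wh\kappa$.
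\item Let $\kappa\colon A\to\bM_S(A)$ be completely positive and let $y\in M$. Put $y_\sigma:=v_\sigma^*\beta_\sigma(y)$ and $\kappa'_{\tau\sigma}(a):=y_\tau^*\phi(\kappa_{\tau\sigma}(a))y_\sigma$. Then $\kappa'$ is completely positive and $\phi[y]_w\circ\wh\kappa_w=\wh{\kappa'}_w$ for all $w$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) From \eqref{eq:tr} and $\beta_\sigma(\phi_w(a))v_\sigma=\phi_{\sigma w}(\alpha_\sigma(a))$ we get, for all $x,y\in M$,
\begin{equation}\label{eq:right}
\phi[y,L_\sigma x]_w(a)=\tr_\sigma\bigl(\phi[y,x]_{\sigma w}(\alpha_\sigma(a))\bigr).
\end{equation}
Next, $\beta_w(L_\tau y)^*=\beta_w(R_\tau)^*\beta_{w\ol\tau}(y^*v_\tau^*)\beta_w(R_\tau)$. Applying \eqref{eq:morphism} to $\id_w\times R_\tau$ gives
\[
\beta_w(R_\tau)\phi_w(a)=\beta_{w\ol\tau}(v_\tau)\phi_{w\ol\tau}(\alpha_w(R_\tau)a).
\]
Therefore
\[
\phi[L_\tau y,x]_w(a)=\beta_w(R_\tau)^*\,\phi[y,x]_{w\ol\tau}(\alpha_w(R_\tau)a).
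\]
Take $(y,x)=(y_\tau,x_\sigma)$ and expand the right hand side by \eqref{eq:decomp}. Only $\pi=\one$ contributes. By Frobenius reciprocity, the elements $V_T:=d_\tau^{-1/2}T\ol R_\tau$ with $T\in\onb(\tau,w)$ form an orthonormal basis of $(\one,w\ol\tau)$. The conjugate equations give $(\id_w\times R_\tau)^*(V_T\times\id_\tau)=d_\tau^{-1/2}T$. Thus
\[
\phi[L_\tau y_\tau,x_\sigma]_w(a)=d_\tau^{-1}\sum_{T\in\onb(\tau,w)}T\,\kappa_{\tau\sigma}(T^*a).
\]
Inserting this into \eqref{eq:right} proves (1).

(2) By \eqref{eq:morphism} we have $\phi(R_\sigma)=v_{\ol\sigma}^*\beta_{\ol\sigma}(v_\sigma)^*R_\sigma$, and hence $\phi(\tr_\sigma(m))=\tr_\sigma(v_\sigma\phi(m)v_\sigma^*)$ for $m\in A$. For $T\in(\tau,\sigma w)$ and $c\in A$, it follows that
\begin{align*}
\phi[y]_w(\tr_\sigma(Tc))&=\tr_\sigma\bigl(\beta_{\sigma w}(y)^*v_{\sigma w}\phi(T)\phi(c)y_\sigma\bigr)\\
&=\tr_\sigma\bigl(\beta_{\sigma w}(y)^*Tv_\tau\phi(c)y_\sigma\bigr)=\tr_\sigma\bigl(Ty_\tau^*\phi(c)y_\sigma\bigr).
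\end{align*}
Apply this to each term of \eqref{eq:hat}.
\end{proof}

For a $\cC$-C*-algebra $A$ and a non-degenerate $(A,A)$-correspondence $F$, the correspondence
\[
\ell^2(\cC;F):=\bigoplus_{\sigma\in\Irr\cC}\alpha(\sigma)\otimes_AF\otimes_A\alpha(\ol\sigma)
\]
has a canonical equivariant structure $\bU$ \cite[Proposition 3.5]{Kit}. We need only its value on the summand $F$ at $\sigma=\one$. For $x\in\alpha(\pi)$ and $\zeta\in F$, the vector $\bU_\pi(x\otimes\zeta)$ is obtained from $x\otimes\zeta$ by inserting, on the right, the normalized standard solution $A\to\alpha(\ol\pi)\otimes_A\alpha(\pi)$.

\begin{df}[{\cite[Definition B]{GKN2}}]\label{df:amenable}
A $\cC$-action on $A$ is \emph{amenable}, or has the \emph{amplified QAP}, if there is a net of contractive vectors $\xi_i\in\ell^2(\cC;A^{\oplus\infty})$, each having finitely many non-zero components, such that
\[
\|\bU_\pi(x\otimes\xi_i)-\xi_i\otimes x\|\to0\quad\text{and}\quad\|\langle\xi_i,\xi_i\rangle x-x\|\to0\qquad(\pi\in\Irr\cC,\ x\in\alpha(\pi)).
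\]
\end{df}

Amenability is invariant under Morita equivalence \cite[Theorem C]{GKN2}, and it is automatic if $\cC$ is amenable \cite{GKN2}. It passes from $A$ to $A\otimes D$ for unital $D$, by using the vectors $\xi_i\boxtimes1$. In Sections \ref{sec:dom}--\ref{sec:morphisms} it enters only through the next lemma.

\begin{lem}\label{lem:AP}
Let $A$ be a standard Kirchberg algebra with an amenable action. For every test set $\cF$ and $\e>0$, there are a finite set $S\subset\Irr\cC$ and a completely positive map $\kappa\colon A\to\bM_S(A)$ such that $\|\wh\kappa_w(a)-a\|<\e$ for $(w,a)\in\cF$.
\end{lem}

\begin{proof}
Embed $\ell^2(\cC;A^{\oplus\infty})$ as a complemented submodule of $\ell^2(A)$. Its equivariant structure becomes a morphism $\lambda\colon A\to\cM(A\otimes\bK)$. Definition \ref{df:amenable} gives $\lambda[\xi_i]_\pi(a)\to a$ for irreducible $\pi$, and hence for all words by \eqref{eq:decomp}. So it suffices to show that $\lambda[\xi]$ is of the form $\wh\kappa$ whenever $\xi$ has finitely many components.

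For $\zeta$ in the summand $F=A^{\oplus\infty}$, the description of $\bU$ above reads
\[
v_\sigma\zeta=d_\sigma^{-1/2}\alpha_\sigma(1_\sigma\otimes\zeta\otimes1_{\ol\sigma})\ol R_\sigma.
\]
Since distinct summands are orthogonal, $\lambda[\zeta',\zeta]_\pi=0$ for $\zeta,\zeta'\in F$ and $\pi\neq\one$. Since $\tr_\sigma(\ol R_\sigma)=R_\sigma$, we also have
\[
L_\sigma\zeta=d_\sigma^{-1/2}\,1_\sigma\otimes\zeta\otimes1_{\ol\sigma}R_\sigma.
\]
Every $b\in A$ equals $\alpha_{\ol\sigma}(\ol R_\sigma^*\alpha_\sigma(b))R_\sigma$, so $\alpha(\ol\sigma)=A\cdot1_{\ol\sigma}R_\sigma$. Consequently $\xi=\sum_{\sigma\in S}L_\sigma\zeta_\sigma$ for a finite set $S$ and some $\zeta_\sigma\in F$. By Lemma \ref{lem:coeff} (1), $\lambda[\xi]=\wh\kappa$ with $\kappa_{\tau\sigma}(a)=\langle\zeta_\tau,a\zeta_\sigma\rangle$.
\end{proof}

\section{Outer actions and domination}\label{sec:dom}

\subsection{Freeness}
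We call a strict action $\beta$ on $B$ \emph{free} if $B$ is purely infinite and simple and
\[
\inf\{\|\beta_\pi(s)^*bs\|\mid s\in B,\ s^*s=1\}=0\qquad(b\in B,\ \pi\in\Irr\cC\setminus\{\one\}).
\]
For outer actions, freeness follows from the proper outerness theorems of Kishimoto \cite{Kishimoto} and Izumi \cite{Izumi}; see also \cite{HM}. We include a short direct proof, which does not use finiteness of the index.

\begin{prop}\label{prop:free}
Let $\rho$ be a unital $*$-endomorphism of a unital purely infinite simple C*-algebra $B$. Suppose that $0$ is the only $c\in B$ with $\rho(a)c=ca$ for all $a\in B$. Then, for every $b\in B$, the infimum $\delta(b)$ of $\|\rho(s)^*bs\|$ over all isometries $s\in B$ is $0$.

Consequently, an outer action on a standard Kirchberg algebra $B$ is free. So are the induced actions on the algebras $\bM_k(B)$ and on their ultraproducts.
\end{prop}

\begin{proof}
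Put $\eta(b):=(\|b\|^2-\delta(b)^2)^{1/2}$. Let $q$ be a projection and put $m:=qb^*(1-\rho(q))bq$. For $0<\gamma<\|m\|$, pure infiniteness provides an isometry $s=qs$ with $s^*ms\geq\gamma$. Then
\[
\delta(b)^2\leq\|s^*b^*\rho(ss^*)bs\|\leq\|s^*b^*\rho(q)bs\|\leq\|b\|^2-\gamma.
\]
Hence $\|(1-\rho(q))bq\|\leq\eta(b)$. Applying this to $1-q$ as well, we get $\|\rho(q)b-bq\|\leq2\eta(b)$. As $B$ has real rank zero, positive contractions lie in the closed convex hull of the projections. Thus
\begin{equation}\label{eq:almost}
\|\rho(a)b-ba\|\leq8\eta(b)\|a\|\qquad(a\in B).
\end{equation}

Put $b_0:=b$. Choose isometries $s_n$ such that $b_{n+1}:=\rho(s_n)^*b_ns_n$ satisfies $\|b_{n+1}\|^2\leq\delta(b_n)^2+4^{-n}$. Since $\delta(b_{n+1})\geq\delta(b_n)$, we have $\eta(b_{n+1})\leq2^{-n}$. By \eqref{eq:almost},
\[
\|b_{n+1}-b_n\|=\|\rho(s_n)^*(b_ns_n-\rho(s_n)b_n)\|\leq8\eta(b_n).
\]
So $b_n$ converges to some $c$ with $\|c\|\geq\delta(b)$, and \eqref{eq:almost} gives $\rho(a)c=ca$ for all $a$. Therefore $\delta(b)=0$.

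For an outer action and $\pi\neq\one$, there is no non-zero bimodule map $B\to\beta(\pi)$. This is the hypothesis for $\rho=\beta_\pi$, and it passes to $\bM_k(B)$ entrywise. Freeness passes to ultraproducts by choosing the isometries coordinatewise.
\end{proof}

\begin{lem}\label{lem:isometries}
Let $\beta$ be a free action on $B$ and let $X\subset B$ be separable. There are isometries $z_n\in B$ and a function $\chi\colon X\to\bC$ such that, as $\min(m,n)\to\infty$,
\[
z_m^*bz_n-\delta_{m,n}\chi(b)\to0,\qquad\beta_\pi(z_m)^*bz_n\to0\qquad(b\in X,\ \pi\in\Irr\cC\setminus\{\one\}).
\]
\end{lem}

\begin{proof}
Consider the following two kinds of conditions on an isometry $s$:
\[
\dist(s^*bs,\bC1)<\e,\qquad\|\beta_\pi(s)^*bs\|<\e.
\]
Each of them persists when $s$ is replaced by $ss'$ for an isometry $s'$. Each of them can also be achieved by such a replacement. For the second kind this is freeness. For the first kind, treat the real and imaginary parts of $s^*bs$ in turn, taking $s'$ in a small spectral subspace.

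Fix isometries $r_1,r_2\in B$ with $r_1^*r_2=0$. Enumerate the conditions, with $b$ running over a countable dense subset of $X$. We obtain isometries $s_k$ with $s_{k+1}\in s_kr_2B$ such that $s_k$ satisfies the first $k$ conditions with $\e=1/k$. The isometries $z_n:=s_nr_1$ have mutually orthogonal ranges, and $z_n\in s_kB$ for $n\geq k$. So for $m,n\geq k$, the element $\beta_\pi(z_m)^*bz_n$ has norm at most $\|\beta_\pi(s_k)^*bs_k\|$. Similarly, if $s_k^*bs_k$ is within $1/k$ of a scalar $\lambda_k$, then $z_m^*bz_n$ is within $1/k$ of $\delta_{m,n}\lambda_k$. The sequence $\lambda_k$ is therefore Cauchy, and we let $\chi(b)$ be its limit. The assertion extends to $X$ by density.
\end{proof}

\subsection{Domination theorem}
The last assertion of the next theorem will be needed in Section \ref{sec:O2}.

\begin{thm}\label{thm:dom}
Let $A$ be a standard Kirchberg algebra with an amenable action. Let $M$ carry a strict action, and let $p\in M$ be an invariant projection such that the action on $pMp$ is free. Let $\phi,\theta\colon A\to M$ be morphisms, $y\in Mp$, and $0\neq x_0\in\phi(1)Mp$. Then there is a bounded path $x_t\in\phi(1)Mp$ with $\phi[x_t]\to\theta[y]$. Moreover, $hx_t=x_t$ for every $h\in\End(\phi)$ with $hx_0=x_0$.
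\end{thm}

\begin{proof}
Put $B:=pMp$. As $B$ is purely infinite and simple, we may multiply $x_0$ on the right by an element of $B$ so that $x_0^*x_0=p$. Apply Lemma \ref{lem:isometries} to the set of all $\phi[x_0]_\pi(a)$, and put $\xi_n:=x_0z_n$. We obtain a state $\chi$ on $A$ such that, as $\min(m,n)\to\infty$,
\begin{equation}\label{eq:base}
\phi[\xi_m,\xi_n]_\one(a)-\delta_{m,n}\chi(a)p\to0,\qquad\phi[\xi_m,\xi_n]_\pi(a)\to0\quad(\pi\neq\one).
\end{equation}

We claim that every completely positive map $\kappa'\colon A\to\bM_S(B)$ is a limit of maps of the form
\begin{equation}\label{eq:elementary}
\kappa_{\tau\sigma}(a)=\sum_{i,j=1}^lb_{i\tau}^*\,\chi(a_i^*aa_j)\,b_{j\sigma}\qquad(a_j\in A,\ b_{j\sigma}\in B).
\end{equation}
By nuclearity, we may assume that $\kappa'$ is a unital completely positive map $\mu\colon A\to\bM_l$ followed by a completely positive map $\bM_l\to\bM_S(B)$. Factor the Choi matrix of the latter and replace $\mu$ by a finite multiple. Then $\kappa'(a)=b^*\mu(a)b$ for a rectangular matrix $b$ over $B$. The GNS representation of $\chi$ is faithful and its image contains no non-zero compact operator. By \cite[Proposition 1.7.1]{BO}, $\mu$ is a limit of compressions of this representation, hence of maps $a\mapsto(\chi(a_i^*aa_j))_{i,j}$. This proves the claim.

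Choose increasing test sets $\cF_k\ni(\one,1)$ whose union is dense in $\cW\times A$. By Lemma \ref{lem:AP}, Lemma \ref{lem:coeff} (2) applied to $\theta$, and the claim, there are maps $\kappa^k$ of the form \eqref{eq:elementary} such that $\wh{\kappa^k}$ is within $1/k$ of $\theta[y]$ on $\cF_k$. Using the data $S$, $a_j$, $b_{j\sigma}$ of $\kappa^k$, put
\[
X_k(n):=\sum_{\sigma\in S}L_\sigma\Bigl(\sum_j\phi(a_j)\xi_nb_{j\sigma}\Bigr)\in\phi(1)Mp.
\]
For $a',a''\in A$ and $b',b''\in B$, we have
\[
\phi[\phi(a')\xi_mb',\phi(a'')\xi_nb'']_\pi(a)=\beta_\pi(b')^*\,\phi[\xi_m,\xi_n]_\pi\bigl(\alpha_\pi(a')^*aa''\bigr)\,b''.
\]
So \eqref{eq:base} allows us to apply Lemma \ref{lem:coeff} (1) in $\ell^\infty(M)/c_0(M)$. For fixed $k$ and $k'$ we get
\[
\phi[X_k(n)]\to\wh{\kappa^k}\quad(n\to\infty),\qquad\phi[X_k(m),X_{k'}(n)]\to0\quad(m,n\to\infty,\ m\neq n).
\]

Hence we can choose $n_1<n_2<\cdots$ such that, on $\cF_k$, the elements $X_k:=X_k(n_k)$ satisfy the following. The coefficient $\phi[X_k]$ is within $2/k$ of $\theta[y]$, and both $\phi[X_k,X_{k+1}]$ and $\phi[X_{k+1},X_k]$ are within $1/k$ of $0$. The sequence $X_k$ is bounded because $X_k^*X_k=\phi[X_k]_\one(1)$. Then
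\[
x_t:=(k-t)^{1/2}X_k+(t-k+1)^{1/2}X_{k+1}\qquad(k-1\leq t\leq k)
\]
is the required path. Finally, $h\in\End(\phi)$ commutes with $\phi(a_j)$, with $L_\sigma$, and with right multiplications. This gives the last assertion.
\end{proof}

\section{Equivariant \texorpdfstring{$\cO_2$}{O2}-embedding}\label{sec:O2}

In this section and the next, $A$ and $B$ are standard Kirchberg algebras, the action on $A$ is amenable, and the action on $B$ is outer. We put $J:=B\otimes\bK$ and $N:=\cM(J)$, and fix a free ultrafilter $\omega$ on $\mathbb{N}$. We use the usual diagonal argument in ultrapowers: countably many norm conditions that can be satisfied approximately by uniformly bounded elements can be satisfied exactly.

\begin{thm}\label{thm:O2}
There is a unital $\cO_2$-stable morphism $A\to B$.
\end{thm}

We first construct a morphism into the ultrapower.

\begin{lem}\label{lem:ultra}
There is a unital morphism $A\otimes\cO_2\to B^\omega$.
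\end{lem}

\begin{proof}
Put $D:=A\otimes\cO_2$ and take a unital representation of $D$ on a separable Hilbert space $\cH\neq0$. Regard $F:=\cH\otimes_\bC B$ as a correspondence over $D\oplus B$. Then $\ell^2(\cC;F)$ is a non-zero $\cC$-$(D,B)$-correspondence. Embedding it in $\ell^2(B)$, we obtain a non-zero morphism $\theta\colon D\to N$.

The convex hull of the projections $1\otimes P_k$ contains an approximate unit $(h_n)$ of $J$ that asymptotically commutes with all $\theta_w(a)$ \cite{Arveson}. Each $h_n$ is invariant. Choose $k_n$ with $h_n\leq1\otimes P_{k_n}$. In $M:=N^\omega$, consider the invariant elements $h:=(h_n)$ and $p:=(1\otimes P_{k_n})$. The corner $pMp$ is the ultraproduct of the algebras $\bM_{k_n}(B)$. Its action is free by Proposition \ref{prop:free}.

Take $f,g\in C_0(0,1]$ with values in $[0,1]$ such that $fg=g$ and $g(1)=1$. Put
\[
y:=f(h)\theta(1),\qquad x_0:=g(h)\theta(1).
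\]
Both lie in $\End(\theta)\cap pMp$, and $yx_0=x_0$. Also $x_0\neq0$, since $g(h_n)\to1$ strictly. Theorem \ref{thm:dom} with $\phi=\theta$ and the diagonal argument give $x\in\theta(1)Mp$ with $\theta[x]=\theta[y]$ and $yx=x$. By Lemma \ref{lem:intertwiner} (1),
\[
x\in\End(\theta)\cap pMp,\qquad x^*x=y^2\neq0,\qquad(x^*x)x=x.
\]

As in \cite{BC}, the last relation yields a non-zero projection $q\in\mathrm{C}^*(x)$. Indeed, $c:=(1-x^*x)^{1/2}$ satisfies $cx=0$, so $u:=x+c$ is an isometry in $1+\mathrm{C}^*(x)$. If $uu^*\neq1$, take $q:=1-uu^*$. Otherwise $c^2=cuu^*c=c^4$, and we take $q:=x^*x$.

The corner $qMq$ contains the unital copy $q\theta(1\otimes\cO_2)$ of $\cO_2$. Hence $[q]=0$ in $\K_0(pMp)$. The same holds for $e:=1\otimes e_{11}$, because $B$ is standard. Since $pMp$ is purely infinite and simple, there is $z\in pMp$ with $z^*z=e$ and $zz^*=q$. Then $\theta[z]$ is a unital morphism into $eMe=B^\omega$.
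\end{proof}

\begin{lem}\label{lem:O2unique}
Any two unital $\cO_2$-stable morphisms $\phi,\psi\colon A\to B^\omega$ are unitarily conjugate.
\end{lem}

\begin{proof}
Apply Theorem \ref{thm:dom} with $M=B^\omega$ and $p=y=x_0=1$, and then the diagonal argument. By Lemma \ref{lem:intertwiner} (1), there are isometric intertwiners in both directions. By Lemma \ref{lem:intertwiner} (2), $\phi\cong\phi\oplus\psi\cong\psi$.
\end{proof}

We pass from $B^\omega$ to $B$ by the reindexing method of \cite{Gabe1}.

\begin{proof}[Proof of Theorem \ref{thm:O2}]
Put $D:=A\otimes\cO_2$. Lemmas \ref{lem:ultra} and \ref{lem:O2unique} apply to $D$ in place of $A$. In particular, there is a unital morphism $D\otimes\cO_2\to B^\omega$. By the Choi--Effros theorem, its underlying $*$-homomorphism lifts to unital completely positive maps $\phi^n\colon D\otimes\cO_2\to B$. Lift each $v_w$ to unitaries $v_w^n\in B$. After passing to a subsequence, multiplicativity and the relations \eqref{eq:morphism} hold asymptotically as $n\to\infty$. Let $\psi^n$ be the family of contractions $\psi^n_w(a):=v_w^n\phi^n(a\otimes1)$ on $D$.

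For every sequence $n_k\to\infty$, the sequence $(\psi^{n_k})_k$ defines a unital morphism $D\to B^\omega$. It is $\cO_2$-stable because it extends to $D\otimes\cO_2$. By Lemma \ref{lem:O2unique}, any two of these morphisms are unitarily conjugate.

Fix a dense sequence $(w_j,a_j)$ in the product of $\cW$ and the unit ball of $D$, and put
\[
d(\psi,\psi'):=\sum_j2^{-j}\|\psi_{w_j}(a_j)-\psi'_{w_j}(a_j)\|.
\]
This metric is invariant under simultaneous unitary conjugation. By the previous paragraph,
\[
\inf_{U\text{ unitary}}d(\Ad U\circ\psi^m,\psi^n)\to0\qquad(m,n\to\infty),
\]
since otherwise two sequences of indices would give non-conjugate morphisms. So a subsequence of $(\psi^n)$ becomes Cauchy after conjugating its terms by suitable unitaries. Conjugation does not change the norms of the errors in multiplicativity or in \eqref{eq:morphism}. Hence the limit is a unital morphism $D\to B$. Its restriction to $A\otimes1$ is $\cO_2$-stable.
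\end{proof}

\section{Existence and uniqueness of morphisms}\label{sec:morphisms}

\subsection{Conventions on equivariant \texorpdfstring{$\KK$}{KK}-theory}
Finite and countable direct sums of copies of $\ell^2(B)$ are identified with $\ell^2(B)$ by scalar unitaries, which are invariant. A \emph{Cuntz pair} is a pair of morphisms $\phi,\psi\colon A\to N$ with $\phi_w(a)-\psi_w(a)\in J$ for all $w$ and $a$. Its class $[\phi,\psi]\in\KK^\cC(A,B)$ is that of the Kasparov module $\phi\oplus\psi$ with the flip operator. This class is additive under direct sums and vanishes if $\phi=\psi$. It is unchanged by simultaneous unitary conjugation and by pointwise norm-continuous deformations of Cuntz pairs over a compact interval. It equals $[\phi]-[\psi]$ if $\phi$ and $\psi$ take values in some $\bM_n(B)$.

We use the following two results. The first is the Cuntz--Thomsen picture of $\KK^\cC$ established in \cite{GKN1}, and the second is \cite[Theorem A]{GKN1}.

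\begin{thm}[Gir\'on Pacheco--Kitamura--Neagu]\label{thm:GKN}
The following hold.
\begin{enumerate}
\item Every element of $\KK^\cC(A,B)$ is the class of a Cuntz pair.
\item If $[\phi,\psi]=0$, there are a morphism $\Xi\colon A\to N$ and a path of unitaries $V_t\in1+\bM_2(J)$ such that $\Ad V_t\circ(\phi\oplus\Xi)\to\psi\oplus\Xi$.
\end{enumerate}
\end{thm}

By Theorem \ref{thm:O2}, we may fix a unital morphism $\theta\colon A\to B$ and a unital copy $\cO_2=\mathrm{C}^*(s_1,s_2)\subset\End(\theta)$. Since $\theta\oplus\theta\cong\theta$, we have $[\theta]=0$. We put
\[
\Theta:=\theta\otimes1\colon A\to N,\qquad\Theta_0:=\Theta\oplus0\colon A\to\bM_2(N).
\]

\subsection{Absorption}
We write $\phi\sim\psi$ if there is a path of unitaries $U_t$ such that, for all $w$ and $a$, the function $t\mapsto(\Ad U_t\circ\phi)_w(a)-\psi_w(a)$ belongs to $C_0([0,\infty),J)$. This is an equivalence relation, and it is compatible with direct sums. The next proof is the Voiculescu--Arveson argument \cite{Arveson}; compare the absorption theorems in \cite{GKN1}.

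\begin{prop}\label{prop:absorb}
Every morphism $\psi\colon A\to N$ satisfies $\psi\oplus\Theta_0\sim\Theta_0$.
\end{prop}

\begin{proof}
Suppose first that $\psi$ is unital and $\cO_2$-stable. Fix a test set $\cF\ni(\one,1)$ and $\e>0$. Take square roots of consecutive differences of a sufficiently quasicentral approximate unit in the convex hull of the $1\otimes P_k$ \cite{Arveson}. This gives invariant positive elements $c_n\leq1\otimes P_{k_n}$ with $\sum_nc_n^2=1$ strictly, such that
\[
\psi_w(a)-\sum_nc_n\psi_w(a)c_n
\]
lies in $J$ for all $(w,a)$ and has norm less than $\e/2$ on $\cF$.

Apply Theorem \ref{thm:dom} in $M=N$ to the morphisms $\theta\otimes e_{11}$ and $\psi$, with $p=1\otimes P_{k_n}$, $x_0=1\otimes e_{11}$ and $y=c_n$. We get $x_n\in(1\otimes e_{11})J$ such that $(\theta\otimes e_{11})[x_n]$ is within $2^{-n-1}\e$ of $\psi[c_n]$ on $\cF$ and on the first $n$ terms of a dense sequence in $\cW\times A$. In particular $\sum_n\|x_n^*x_n-c_n^2\|<\infty$. So $X:=\sum_n(1\otimes e_{n1})x_n$ converges strictly, and $\Theta[X]=\sum_n(\theta\otimes e_{11})[x_n]$. Thus $\Theta[X]-\psi$ takes values in $J$ and has norm less than $\e$ on $\cF$.

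Repeat this for increasing test sets with dense union and $\e=1/k$, obtaining a bounded sequence $X_k$. Multiply the $X_k$ on the left by scalar isometries with mutually orthogonal ranges. These belong to $\End(\Theta)$, so $\Theta[X_k]$ is unchanged, and now $\Theta[X_k,X_l]=0$ for $k\neq l$. Interpolating as in Theorem \ref{thm:dom}, we get a bounded path $X_t$ with $\Theta[X_t]=\psi$ in
\[
Q:=C_b([0,\infty),N)/C_0([0,\infty),J).
\]
After discarding an initial segment, we may replace $X_t$ by the isometry $X_t(X_t^*X_t)^{-1/2}$ without affecting this equality. By Lemma \ref{lem:intertwiner} (1), $(X_t)$ is an intertwiner from $\psi$ to $\Theta$ in $Q$. The formula of Lemma \ref{lem:intertwiner} (2), applied for each $t$, defines a path of unitaries. It shows that $\Theta\oplus\psi\sim\Theta$.

If $\psi$ is only unital, its infinite repeat $\psi^\infty$ is $\cO_2$-stable. Hence
\[
\Theta\oplus\psi\sim\Theta\oplus\psi^\infty\oplus\psi\sim\Theta\oplus\psi^\infty\sim\Theta.
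\]
For general $\psi$, Kasparov's stabilization theorem shows that the unit of $\psi\oplus\Theta_0$ and its complement are both equivalent to $1_N$. So $\psi\oplus\Theta_0$ is unitarily conjugate to $\psi'\oplus0$ with $\psi'$ unital, and
\[
\psi\oplus\Theta_0\sim\psi\oplus\Theta_0\oplus\Theta\sim\psi'\oplus\Theta\oplus0\sim\Theta_0.\qedhere
\]
\end{proof}

The following path moves compact perturbations of $\Theta$ into the first coordinate. This device is due to Gabe \cite{Gabe2} and is also used in \cite{GS}.

\begin{lem}\label{lem:path}
There is a path of unitaries $u_t\in1+J$ with $u_0=1$ and $\Ad u_t\circ\Theta=\Theta$ that has the following property. For all $b\in J$ and $w\in\cW$, the elements $u_tb$ and $\beta_w(u_t)b$ converge in norm to elements of $(1\otimes e_{11})J$.
\end{lem}

\begin{proof}
The isometries $r_n:=s_2^{n-1}s_1$ have mutually orthogonal ranges. We construct $u_t\in1+\cO_2\otimes\bK\subset\End(\Theta)$ such that
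\[
u_t(1\otimes e_{n1})=r_n\otimes e_{11}\qquad(t\geq n).
\]
Suppose that the path is defined up to $t=n-1$ and that $u_{n-1}\in1+\cO_2\otimes\bM_m$ for some $m\geq n$. The partial isometries $1\otimes e_{n1}$ and $z:=u_{n-1}^*(r_n\otimes e_{11})$ have the same source. Their ranges are orthogonal to $1\otimes P_{n-1}$ and to the range of $1\otimes e_{m+1,1}$. Rotate $1\otimes e_{n1}$ to $1\otimes e_{m+1,1}$, and then rotate the latter to $z$. This gives a path of unitaries in $1+\cO_2\otimes\bM_{m+1}$ that starts at $1$, fixes $1\otimes P_{n-1}$, and finally carries $1\otimes e_{n1}$ to $z$. Multiplying it on the left by $u_{n-1}$ defines $u_t$ on $[n-1,n]$.

For a finite matrix $b$, both $u_tb$ and $\beta_w(u_t)b$ are eventually constant and lie in the first row. The general case follows by density.
\end{proof}

\subsection{Classification of morphisms}

\begin{proof}[Proof of Theorem \ref{main:3}]
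If $\Ad U_t\circ\phi\to\psi$, then $\Ad U_0\circ\phi$ is homotopic to $\psi$, so $[\phi]=[\psi]$. Thus the map is well defined. Let $u_t$ be as in Lemma \ref{lem:path}. We put $\tilde u_t:=u_t\oplus u_t$, so that $\Ad\tilde u_t\circ\Theta_0=\Theta_0$.

\emph{Surjectivity.} Let $\mathbf{x}\in\KK^\cC(A,B)$, and write $\mathbf{x}=[\phi,\psi]$ by Theorem \ref{thm:GKN} (1). Let $U_t$ witness $\psi\oplus\Theta_0\sim\Theta_0$, and put $\phi':=\Ad U_0\circ(\phi\oplus\Theta_0)$. Deforming the second entry over $[0,\infty]$, we get
\[
\mathbf{x}=[\phi',\Ad U_0\circ(\psi\oplus\Theta_0)]=[\phi',\Theta_0].
\]
We have
\[
(\Ad\tilde u_t\circ\phi')_w(a)=(\Theta_0)_w(a)+\beta_w(\tilde u_t)\bigl(\phi'_w(a)-(\Theta_0)_w(a)\bigr)\tilde u_t^*.
\]
By Lemma \ref{lem:path}, the last term converges in norm to an element of $\bM_2(B)\otimes e_{11}$. So $\Ad\tilde u_t\circ\phi'$ converges to a morphism of the form
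\[
\phi_0\otimes e_{11}+(\theta\oplus0)\otimes(1-e_{11}),
\]
where $\phi_0\colon A\to\bM_2(B)$ is a morphism. This is a deformation of Cuntz pairs, and hence
\[
\mathbf{x}=[\phi_0]-[\theta]=[\phi_0\oplus\theta].
\]
The unit of $\phi_0\oplus\theta$ is a non-zero projection. Its $\K_0$-class is the image of $[1_A]=0$, so it is equivalent to $1_B$. Therefore $\phi_0\oplus\theta$ is isomorphic to a unital morphism $A\to B$, and this morphism represents $\mathbf{x}$.

\emph{Injectivity.} Let $\phi,\psi\colon A\to B$ be unital morphisms with $[\phi]=[\psi]$. Apply Theorem \ref{thm:GKN} (2) to $(\phi\otimes e_{11},\psi\otimes e_{11})$, and include the zero summand in $\Xi$. We obtain a morphism $\Xi\colon A\to N$ and a path of unitaries $V_t$ on $B\oplus\ell^2(B)$, with $V_t-1$ compact, such that
\[
\Ad V_t\circ(\phi\oplus\Xi)\to\psi\oplus\Xi.
\]
Let $U_t$ witness $\Xi\oplus\Theta_0\sim\Theta_0$, and put $V'_t:=(1\oplus U_t)(V_t\oplus1)(1\oplus U_t)^*$. Then $V'_t-1$ is compact and
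\begin{equation}\label{eq:stable}
\Ad V'_t\circ(\phi\oplus\Theta_0)\to\psi\oplus\Theta_0.
\end{equation}

By Lemma \ref{lem:path}, the norm limit $j(b):=\lim_{r\to\infty}(1\oplus\tilde u_r)b(1\oplus\tilde u_r)^*$ exists for compact $b$. It defines a $*$-homomorphism into the corner $\bM_3(B)$ given by the summand $B$ and the first coordinates of the two copies of $\ell^2(B)$. So $V''_t:=1+j(V'_t-1)$ is a path of unitaries. Conjugation by $1\oplus\tilde u_r$ fixes both $\phi\oplus\Theta_0$ and $\psi\oplus\Theta_0$. Hence replacing $V'_t$ by $V''_t$ does not change the norms of the errors in \eqref{eq:stable}. Restricting to the corner $\bM_3(B)$, we see that $\phi\oplus\theta\cong\psi\oplus\theta$ as morphisms into matrices over
\[
B_{\mathfrak{c}}:=C_b([0,\infty),B)/C_0([0,\infty),B).
\]

Now apply Theorem \ref{thm:dom} with $M=B$ and $p=y=x_0=1$. By Lemma \ref{lem:intertwiner} (1), there are isometric intertwiners in $B_{\mathfrak{c}}$ from $\theta$ to $\phi$ and from $\theta$ to $\psi$. By Lemma \ref{lem:intertwiner} (2),
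\[
\phi\cong\phi\oplus\theta\cong\psi\oplus\theta\cong\psi\qquad\text{over }B_{\mathfrak{c}}.
\]
The resulting unitary of $B_{\mathfrak{c}}$ lifts to a path of unitaries by polar decomposition on a tail. Thus $\phi$ and $\psi$ are asymptotically unitarily equivalent.
\end{proof}

\section{Classification of actions}\label{sec:class}

\subsection{Intertwining argument}
We use an asymptotic form of Elliott's intertwining argument; see \cite{Szabo} for groups and \cite{GN} for tensor categories. We include a proof of the version we need.

\begin{lem}\label{lem:Elliott}
Let $A$ and $B$ be separable unital C*-algebras with strict actions. Let $\phi\colon A\to B$ and $\psi\colon B\to A$ be unital morphisms such that $\psi\phi$ and $\phi\psi$ are asymptotically unitarily equivalent to the identities. Then $\phi$ is homotopic, through unital morphisms, to an isomorphism.
\end{lem}

\begin{proof}
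The hypothesis is preserved when $\phi$ or $\psi$ is conjugated by a unitary. Say that $(\phi,\psi)$ is \emph{$(\cF,\e)$-controlled} if there is a path of unitaries $V_t$ with $V_0=1$ such that $\Ad V_t\circ\psi\phi$ converges to $\id$ and is within $\e$ of $\id$ on $\cF$ for all $t\geq0$. After conjugating $\psi$, we may assume that $(\phi,\psi)$ is $(\emptyset,1)$-controlled.

Suppose that $(\phi,\psi)$ is $(\cF,\e)$-controlled. Let $\cG$ be a test set for $B$ that contains $(w,\phi_w(a))$ for all $(w,a)\in\cF$. Choose a path $U_t$ with $\Ad U_t\circ\phi\psi\to\id$. Shifting the parameter, we may assume that this is within $\e/2$ of $\id$ on $\cG$ for all $t\geq0$. Put $\phi':=\Ad U_0\circ\phi$. The path $U_tU_0^*$ shows that $(\psi,\phi')$ is $(\cG,\e/2)$-controlled.

The morphisms $\phi^t:=\Ad U_t\circ\phi\circ\Ad V_t^*$ satisfy $\phi^0=\phi'$ and
\[
\|\phi^t_w(a)-\phi_w(a)\|\leq\|a-(\Ad V_t\circ\psi\phi)_w(a)\|+\|(\Ad U_t\circ\phi\psi)_w(\phi_w(a))-\phi_w(a)\|.
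\]
The right hand side tends to $0$ for every $(w,a)$, and it is at most $2\e$ on $\cF$. So $\phi'$ is homotopic to $\phi$ through morphisms that stay within $2\e$ of $\phi$ on $\cF$.

Apply this step alternately to the two morphisms, using increasing test sets with dense unions. The errors are summable, so the two sequences of morphisms converge. Their limits are mutually inverse by the control conditions. The homotopies concatenate to a homotopy from $\phi$ to the first limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:1}]
Choose non-zero projections $p\in A$ and $q\in B$ with trivial $\K_0$-classes. The corners $pAp$ and $qBq$ are standard, and their actions are amenable and outer. The equivariant imprimitivity bimodules $Ap$ and $qB$ transport $\mathbf{x}$ to an invertible class $\mathbf{x}'\in\KK^\cC(pAp,qBq)$.

By Theorem \ref{main:3}, $\mathbf{x}'$ and its inverse are represented by unital morphisms $\phi$ and $\psi$. By the same theorem, $\psi\phi$ and $\phi\psi$ are asymptotically unitarily equivalent to the identities. Lemma \ref{lem:Elliott} gives an isomorphism $\Phi$ with $[\Phi]=\mathbf{x}'$. Then $E:=Ap\otimes_\Phi qB$ is an equivariant imprimitivity $(A,B)$-bimodule representing $\mathbf{x}$.

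In case (1), $E\cong B$ as a Hilbert $B$-module by the Brown--Green--Rieffel theorem. In case (2), $E$ is a non-zero finitely generated projective module with class $[1_A]\otimes\mathbf{x}=[1_B]$, so again $E\cong B$. In both cases the left action is a $*$-isomorphism $A\to B$. The equivariant structure of $E$ makes it a cocycle conjugacy.
\end{proof}

\subsection{Applications}
Tensoring with a simple C*-algebra preserves outerness \cite[Lemma 4.11]{Kit}. By \cite[Theorem 3.19]{AKK}, the inclusion $A\to A\otimes\cO_\infty$ is a $\KK^\cC$-equivalence and $A\otimes\cO_2$ is $\KK^\cC$-equivalent to $0$.

We also recall two existence results from \cite[Theorem F, Corollary G]{GKN2}. Every amenable action on a non-zero separable nuclear C*-algebra is $\KK^\cC$-equivalent to an amenable outer action on a unital Kirchberg algebra. In addition, there is an amenable outer $\cO_2$-stable action on $\cO_2$. We denote this action by $\gamma$; it is $\KK^\cC$-equivalent to $0$. When $\cC$ is amenable, both results are already contained in \cite{Kit}.

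\begin{cor}\label{cor:bijection}
Every amenable $\cC$-action on a separable nuclear C*-algebra is $\KK^\cC$-equivalent to an amenable outer action on a stable Kirchberg algebra, and the latter is unique up to cocycle conjugacy.
\end{cor}

\begin{proof}
For existence, stabilize the actions just recalled, using $\gamma$ for the zero algebra. Uniqueness is Theorem \ref{main:1} (1).
\end{proof}

\begin{cor}\label{cor:absorb}
Let $\alpha$ be an outer $\cC$-action on a Kirchberg algebra $A$.
\begin{enumerate}
\item If $\alpha$ is amenable, it is cocycle conjugate to $\alpha\otimes\id_{\cO_\infty}$.
\item Up to cocycle conjugacy, $\gamma$ is the only amenable outer action on $\cO_2$ that is $\KK^\cC$-equivalent to $0$.
\item If $A$ is unital, then $\alpha$ is amenable if and only if $\alpha\otimes\id_{\cO_2}$ is cocycle conjugate to $\gamma$.
\end{enumerate}
\end{cor}

\begin{proof}
A Kirchberg algebra is either unital or stable. So (1), (2), and the forward implication of (3) follow from Theorem \ref{main:1}.

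For the converse in (3), suppose that $\alpha\otimes\id_{\cO_2}$ is amenable. Put $E:=\ell^2(\cC;A^{\oplus\infty})$, and let $\xi_i\in E\boxtimes\cO_2$ be a net as in Definition \ref{df:amenable}. Take a state $\chi$ on $\cO_2$ with GNS space $\cH$ and cyclic vector $\Omega$. The assignment $\xi\boxtimes b\mapsto\xi\otimes b\Omega$ extends to a contraction
\[
E\boxtimes\cO_2\to E\otimes_\bC\cH\cong E.
\]
It applies $\id\otimes\chi$ to inner products and is compatible with $\bU$. So the images of the $\xi_i$, truncated to finitely many components, show that $\alpha$ is amenable.
\end{proof}

In particular, if an outer action $\alpha$ on a unital Kirchberg algebra is not amenable, then $\alpha\otimes\id_{\cO_2}$ and $\gamma$ are $\KK^\cC$-equivalent outer actions on $\cO_2$ that are not cocycle conjugate. This is the sharpness of Theorem \ref{main:1} mentioned in the introduction.

Finally, let $B\subset A$ be an irreducible unital inclusion of Kirchberg algebras of finite Watatani index, with conditional expectation $E$. With the inner product $E(x^*y)$, the algebra $A$ is a dualizable object $Q\in\Corr(B)$. Its multiplication and unit make it a Q-system. Let $\cC$ be a countable model of the full unitary tensor subcategory generated by $Q$. It acts outerly on $B$ by definition. We call $(\cC,Q)$ the \emph{standard invariant} of the inclusion, and we say that it is amenable if $\cC$ is. This holds for all inclusions of finite depth.

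\begin{cor}\label{cor:inclusion}
Let $B_1\subset A_1$ and $B_2\subset A_2$ be inclusions as above, with amenable standard invariants $(\cC_1,Q_1)$ and $(\cC_2,Q_2)$. The inclusions are isomorphic if and only if there are
\begin{itemize}
\item a unitary monoidal equivalence $\cC_1\simeq\cC_2$ that carries $Q_1$ to a Q-system unitarily isomorphic to $Q_2$, and
\item a $\KK^{\cC_1}$-equivalence from $B_1$ to $B_2$, for the resulting actions, that sends $[1_{B_1}]$ to $[1_{B_2}]$.
\end{itemize}
\end{cor}

\begin{proof}
The condition is necessary because the conditional expectation of an irreducible inclusion of finite index is unique. Conversely, Theorem \ref{main:1} (2) gives a cocycle conjugacy $\Phi\colon B_1\to B_2$. Its component at $Q_1$, followed by the isomorphism of Q-systems, is a linear bijection $\Psi\colon A_1\to A_2$ with
\[
E_2(\Psi(x)^*\Psi(y))=\Phi(E_1(x^*y))\qquad(x,y\in A_1).
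\]
The equivariant structure of $\Phi$ is natural and compatible with tensor products. Applying this to the multiplication and the unit of $Q_1$, we see that $\Psi$ is multiplicative and extends $\Phi$. Taking $x=1$ gives $E_2\Psi=\Phi E_1$. Hence
\[
E_2(\Psi(x)^*\Psi(y))=E_2(\Psi(x^*)\Psi(y))\qquad(x,y\in A_1).
\]
Since $E_2$ is faithful, $\Psi(x)^*=\Psi(x^*)$. So $\Psi$ is an isomorphism of the inclusions.
\end{proof}

\end{document}
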